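\documentclass[11pt]{amsart}
\usepackage{lmodern,amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\BC}{{\mathbb{C}}}
\newcommand{\BG}{{\mathbb{G}}}
\newcommand{\BQ}{{\mathbb{Q}}}
\newcommand{\BR}{{\mathbb{R}}}
\newcommand{\BZ}{{\mathbb{Z}}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CU}{{\mathcal U}}
\newcommand{\CX}{{\mathcal X}}
\newcommand{\CZ}{{\mathcal Z}}
\newcommand{\FM}{{\mathfrak{M}}}
\newcommand{\FW}{{\mathfrak{W}}}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title[K\"ahler monodromy]{K\"ahler monodromy for hyper-K\"ahler varieties via locally trivial deformations}
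\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any hyper-K\"ahler variety of $K3^{[n]}$-type or of generalized Kummer type. We remove an explicit hyperplane arrangement from its complexified movable cone, and show that the fundamental groupoid of the complement acts on the derived categories of the birational models of $X$. This is the form of the $D$-equivalence conjecture that mirror symmetry predicts, and it also holds with a twist by a Brauer class. The main step is that the Fourier--Mukai kernels of a flop, and the relations among them, are constant in locally trivial families.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

All varieties are defined over $\BC$. The $D$-equivalence conjecture \cite{BO,K} asks that birational Calabi--Yau varieties be derived equivalent. Behind it stands a more precise prediction of mirror symmetry: the birational models are large volume limits of a single K\"ahler moduli space, on which their derived categories form a local system.

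We spell this out for a hyper-K\"ahler variety $X$. Let $N=\mathrm{Pic}(X)$, equipped with the Beauville--Bogomolov--Fujiki form, and let $\Mov(X)\subset N_\BR$ be the \emph{interior} of the movable cone. A locally finite set of walls $W^\perp$, $W\in N$, cuts $\Mov(X)$ into chambers. Each chamber $C$ is the ample cone of a hyper-K\"ahler birational model $X_C$, and adjacent chambers give a flop $X_C\to Z\leftarrow X_{C'}$.

Let $\CM\subset N_\BR+i\Mov(X)$ be the complement of a locally finite, $N$-invariant collection of hyperplanes of the form $(B+i\omega,W)=c$, where $W^\perp$ is a wall and $c\in\BR$. It contains the convex tubes $U_C=N_\BR+iC$. A \emph{monodromy action} on $\CM$ assigns to each homotopy class of paths $\gamma$ from $U_C$ to $U_{C'}$ an isomorphism class of equivalences
\[
\Phi_\gamma: D^b(X_C)\xrightarrow{\simeq} D^b(X_{C'}),
\]
subject to the following conditions.
\begin{enumerate}
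\item[(i)] Concatenation of paths corresponds to composition of functors.
\item[(ii)] For $L\in N$ we have $\Phi_{\gamma+L}\simeq L\otimes\Phi_\gamma(L^{-1}\otimes-)$.
\item[(iii)] If the imaginary part of $\gamma$ crosses one wall once, then the kernel of $\Phi_\gamma$ is supported on $X_C\times_Z X_{C'}$, and over the smooth locus of $Z$ it is the structure sheaf of the graph.
\end{enumerate}
Such an action yields a homomorphism $\pi_1(\CM/N)\to \mathrm{Aut}\,D^b(X)$ which extends the action of $\mathrm{Pic}(X)$.

\begin{conj}[K\"ahler monodromy]\label{conj}
For every hyper-K\"ahler variety $X$, there is a monodromy action on some $\CM$ as above.
\end{conj}

We prove this for the two known infinite series of deformation types, with no condition on the Picard number or on the period of $X$.

\begin{thm}\label{thm0.2}
Conjecture \ref{conj} is true for all varieties of $K3^{[n]}$-type and all varieties of generalized Kummer type.
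\end{thm}

The existence of an equivalence between two birational models is by now established for the known deformation types. Halpern-Leistner \cite{DHL} treated moduli spaces of stable objects on $K3$ surfaces by means of windows. Maulik--Shen--Yin--Zhang \cite{MSYZ} treated all varieties of $K3^{[n]}$-type by means of hyperholomorphic bundles. Their method was carried over to the $OG10$-type by Hartlieb--Shah \cite{HS}, and to the Kummer type by Donovan--Wang--Zhang \cite{DWZ}; for the $OG6$-type see \cite{Ling}. That method crosses each wall through an auxiliary variety chosen for the wall, and it does not address relations among the resulting functors.

Monodromy actions have mostly been studied in local situations. Examples are Slodowy varieties \cite{ABM}, quotients of quasi-symmetric representations and quiver varieties \cite{HLS}, and threefold flops \cite{DW}. For symplectic resolutions the prediction is due to Bezrukavnikov and Okounkov, and local equivalences were constructed by Kaledin \cite{Kal}.

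Our proof gives an explicit space $\CM$ and allows Brauer classes. Let $\dim X=2n\geq4$. Following \cite{Torelli,Wie}, we view $H^2(X,\BZ)$ as the orthogonal complement of a primitive vector $v$ in the Mukai lattice $\widetilde\Lambda$ of $X$. We have
\[
(\mathrm{rk}\,\widetilde\Lambda,\ v^2)=(24,\ 2n-2)\quad\text{or}\quad(8,\ 2n+2)
\]
for the two types, and we set $e=-2$ or $e=0$ accordingly. Given a wall $W^\perp$, consider all decompositions
\begin{equation}\label{partition}
v=v_1+\dots+v_k,\qquad v_a\in\widetilde\Lambda\cap(\BQ v+\BQ W),\quad v_a^2\geq e,\quad (v_a,v)>0.
\end{equation}
Let $\CU_W$ be the set of their nonempty proper partial sums. It is finite because $W^2<0$. We define $\CM_X$ by removing from $N_\BR+i\Mov(X)$ the loci
\begin{equation}\label{disc}
(B+i\omega,u)\in \tfrac12(u,v)+\BZ,\qquad u\in\CU_W,
\end{equation}
for all walls $W^\perp$ meeting $\Mov(X)$.

\begin{thm}\label{thm0.3}
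Let $X$ be a variety of $K3^{[n]}$-type or of generalized Kummer type. Let $\alpha$ lie in the image of $H^2(X,\BQ)\to\mathrm{Br}(X)$. Then there is a monodromy action on $\CM_X$ by equivalences
\[
\Phi_\gamma:D^b(X_C,\alpha)\xrightarrow{\simeq}D^b(X_{C'},\alpha).
\]
\end{thm}

For the $K3^{[n]}$-type every Brauer class is of this form. If $B\in N_\BR$ is very general, then the convex set $B+i\Mov(X)$ lies in $\CM_X$. Hence all the birational models, of which there may be infinitely many, can be identified at once.

\begin{cor}
For $X,\alpha$ as above and very general $B\in N_\BR$, there are equivalences $\Phi_B^{C,C'}:D^b(X_C,\alpha)\to D^b(X_{C'},\alpha)$, one for each pair of chambers, such that
\[
\Phi_B^{C',C''}\circ\Phi_B^{C,C'}\simeq\Phi_B^{C,C''}.
\]
\end{cor}

In particular we recover the main theorems of \cite{MSYZ,DWZ} without hyperholomorphic bundles. On a moduli space of stable objects, the equivalences and their relations come from Halpern-Leistner's window theorem. The new ingredient is Theorem \ref{transport}, which is not specific to any deformation type. Deformation theory carries an equivalence only to the general member of a family, whereas Theorem \ref{transport} carries a flop kernel to \emph{every} member of a locally trivial one. The idea of studying a contraction by deforming it locally trivially to a wall-crossing is due to Bakker--Lehn \cite{BL}.

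We do not prove Conjecture \ref{conj} for other deformation types, we do not cross divisorial walls, and we obtain nothing for general Calabi--Yau varieties. The authors of \cite{MSYZ} ask how their approach is related to that of \cite{DHL}. We show that the second reaches every variety that the first does, but we do not know whether the functors agree.

\section{Flop kernels in families}

\subsection{Flop kernels}\label{sect1.1}
We work with complex analytic spaces. Let $\Delta$ be a disc or a point, and let $\CZ\to\Delta$ be a proper family of normal spaces with rational singularities. We assume that it is \emph{locally trivial}: each point of $\CZ$ has a neighborhood isomorphic over $\Delta$ to a product $U\times D$, with $D\subset\Delta$ a disc. We call such a neighborhood a \emph{product chart}.

Let $\CX\to\CZ\leftarrow\CX'$ be proper maps, with $\CX,\CX'$ smooth over $\Delta$, which are small resolutions on each fiber. They are isomorphisms over the smooth locus of $\CZ$. For an open set $V\subset\CZ$, we write $V^\circ$ for its smooth locus and $\CX_V$ for its preimage in $\CX$.

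On a product chart $V=U\times D$, the vector field $\partial_t$ extends from $V^\circ$ to $\CX_V$ by Hartogs' theorem. Since $\CX_V\to V$ is proper, its flow gives a trivialization
\[
\CX_V\simeq X_U\times D.
\]
The same holds for $\CX'$.

Consider complexes $K\in D^b_{\mathrm{coh}}(\CX_V\times_\Delta\CX'_V)$ which are set-theoretically supported on $\CX_V\times_V\CX'_V$. This support is proper over both factors. So the convolution $K'\circ K$ of such complexes is defined, and it commutes with restriction to open subsets of $V$ and to fibers over $\Delta$. The unit is the structure sheaf $\CO_\delta$ of the diagonal.

We call $K$ a \emph{flop kernel} over $V$ if it is invertible under convolution and is given an isomorphism, over $V^\circ$, with the structure sheaf of the graph. Isomorphisms of flop kernels are required to respect these identifications. An invertible function on $V^\circ$ extends to $V$, so any isomorphism of the underlying complexes can be rescaled to one of flop kernels.

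\begin{lem}\label{ext}
Let $K$ be a flop kernel over $V$.
\begin{enumerate}
\item[(a)] We have $\Ext^{<0}(K,K)=0$ and $\Hom(K,K)=\CO(V)$.
\item[(b)] If $V$ is Stein, then a class in $\Ext^1(K,K)$ which vanishes over $V^\circ$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
Convolution with $K$ is an equivalence compatible with restriction, so we may assume $K=\CO_\delta$. Then (a) is clear. There is an exact sequence
\[
0\to H^1(\CX_V,\CO)\to\Ext^1(\CO_\delta,\CO_\delta)\to H^0(\CX_V,T_{\CX/\Delta}).
\]
For Stein $V$ the first term vanishes, because the singularities are rational. A vector field which vanishes on a dense open set is zero, and (b) follows.
\end{proof}

\begin{lem}\label{glue}
Two flop kernels which are isomorphic locally on $V$ are uniquely isomorphic. Flop kernels on the members of a finite open cover of $V$, isomorphic on the overlaps, glue to a flop kernel over $V$.
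\end{lem}

\begin{proof}
Let $K_1,K_2$ be locally isomorphic. By Lemma \ref{ext}(a), the direct image of $R\mathcal{H}om(K_1,K_2)$ on $V$ has no negative cohomology. Hence the morphisms from $K_1$ to $K_2$ form a sheaf on $V$. The local isomorphisms of flop kernels are unique by the same lemma, so they glue.

Complexes on two open sets can always be glued along an isomorphism on the intersection. By the first assertion and induction, the given kernels glue on a neighborhood of $\CX_V\times_V\CX'_V$, and we extend the result by zero. Their inverses glue in the same way. The two convolutions are locally, hence globally, isomorphic to $\CO_\delta$.
\end{proof}

\begin{lem}\label{diag}
Let $G$ be an invertible complex on $\CX_V\times_\Delta\CX_V$ whose support is the diagonal. If $G\simeq\CO_\delta$ away from a subset of codimension $\geq2$ in the diagonal, then $G\simeq\CO_\delta$.
\end{lem}

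\begin{proof}
The transform of a skyscraper sheaf $\CO_x$ is supported at $x$, is simple, and has no negative self-extensions. So it is a shift of $\CO_x$ by \cite[Lemma 4.5]{FM}. The direct image of $G$ on the first factor therefore has one-dimensional derived fibers, and it is a shifted line bundle. The shift is zero on a dense open set, hence everywhere. Thus $G$ is a sheaf which is torsion-free over the first factor. The ideal of the diagonal annihilates it generically, hence everywhere. So $G$ is a line bundle on the diagonal, and it is trivial by Hartogs' theorem.
\end{proof}

\subsection{Rigidity}
We write $K_t$ for the derived restriction of $K$ to the fiber over $t\in\Delta$.

\begin{prop}\label{rigid}
Let $K$ be a flop kernel over a product chart $U\times D$, and let $t_0\in D$. Then $K$ is isomorphic to the pullback of $K_{t_0}$.
\end{prop}

\begin{proof}
By Lemma \ref{glue} we may assume that $U$ is Stein. Convolving $K$ with the inverse of the pullback of $K_{t_0}$, we obtain a flop kernel $G$ on $X_U\times X_U\times D$ with $G_{t_0}\simeq\CO_\delta$. We have to show that $G\simeq\CO_\delta$.

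Let $G_\epsilon$ be the pullback of $G$ along the flat map
\[
D\times\mathrm{Spec}\,\BC[\epsilon]/\epsilon^2\to D,\qquad t\mapsto t+\epsilon.
\]
Viewed on $X_U\times X_U\times D$, it sits in an exact triangle $G\to G_\epsilon\to G$. The class of this triangle is the Kodaira--Spencer class $\kappa\in\Ext^1(G,G)$. Over $U^\circ\times D$ the family $G$ is constant, so $\kappa$ vanishes there. Lemma \ref{ext}(b) gives $\kappa=0$.

A splitting of the triangle induces a connection in the direction $\partial_t$ on every cohomology sheaf of $G$. The annihilators of these sheaves are therefore stable under $\partial_t$, and the support of $G$ is a union of discs $\{\mathrm{pt}\}\times D$. Its fiber over $t_0$ is the support of $G_{t_0}$, which is the diagonal. So $G$ is supported on the diagonal, and Lemma \ref{diag} applies.
\end{proof}

\begin{thm}\label{transport}
Let $\Delta'\subset\Delta$ be a relatively compact disc and let $t\in\Delta'$. Restriction gives a bijection from isomorphism classes of flop kernels over $\CZ_{\Delta'}$ to isomorphism classes of flop kernels over $\CZ_t$.
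\end{thm}

\begin{proof}
Fix $t_0\in\Delta$. Choose finitely many product charts $\varphi_i:U_i\times D\hookrightarrow\CZ$ with $t_0\in D$, and relatively compact open subsets $U_i'\subset U_i$ which cover $\CZ_{t_0}$. Put $V_i=\varphi_i(U_i\times D)$ and $V_i'=\varphi_i(U_i'\times D)$. By compactness we can shrink $D$ so that
\begin{itemize}
\item the sets $V_i'$ cover $\CZ_D$, and
\item if $z\in U_i'$ and the disc $\varphi_i(\{z\}\times D)$ meets $V_j'$, then this disc lies in $V_j$.
\end{itemize}
These choices do not involve any kernel, and both properties persist for smaller discs.

Take any $t\in D$ and a flop kernel over $\CZ_t$. Pull it back in each chart to a flop kernel $K_i$ over $V_i$. Let $U_{ij}\subset U_i'$ be the open set of points whose disc meets $V_j'$. Then $\varphi_i(U_{ij}\times D)$ is a product chart, and
\[
V_i'\cap V_j'\subset\varphi_i(U_{ij}\times D)\subset V_i\cap V_j.
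\]
On this chart $K_i$ and $K_j$ have the same fiber over $t$, so they are isomorphic by Proposition \ref{rigid}. By Lemma \ref{glue} the kernels $K_i|_{V_i'}$ glue to a flop kernel over $\CZ_D$. The same two results show that this extension is unique.

Thus the sets of flop kernels over the fibers $\CZ_t$ form a covering space of $\Delta$, and this covering is trivial. A section of it gives compatible kernels over finitely many discs covering $\Delta'$, which glue by Lemma \ref{glue}.
\end{proof}

\subsection{Walls and contractions}
Let $X$ be as in Theorem \ref{thm0.3}. We use the following facts.

The walls are the hyperplanes orthogonal to the MBM classes of type $(1,1)$. The property of being MBM is invariant under deformations in which the class stays of type $(1,1)$ \cite{AV,Mon}. There is a constant $c$, depending only on the deformation type, such that primitive MBM classes satisfy $-c\leq W^2<0$ \cite{AV2}. The cone $\Mov(X)$ is a chamber for the subset of walls defined by stably prime exceptional classes, and this subset is deformation invariant in the same sense \cite[Section 6]{Torelli}.

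The walls stratify $\Mov(X)$ into relatively open convex cones, which we call \emph{facets}; the chambers are the open facets. An integral class in a facet $F$ has an ample model $Z_F$, which depends only on $F$. If $F\subset\overline C$, we have a small contraction $X_C\to Z_F$.

\begin{prop}\label{family}
There is a projective deformation $\CX\to\Delta$ of $X=\CX_0$ over a disc, to which all line bundles on $X$ extend, with the following properties.
\begin{enumerate}
\item[(a)] Some fiber $\CX_{t_1}$ has maximal Picard number.
\item[(b)] For every $t$, the walls of $\CX_t$ which meet the positive cone of $N_\BR$ are those of $X$. Moreover $\Mov(\CX_t)\cap N_\BR=\Mov(X)$.
\item[(c)] All the contractions $X_C\to Z_F$ extend to families $\CX_C\to\CZ_F$ over $\Delta$ as in Section \ref{sect1.1}.
\end{enumerate}
\end{prop}

\begin{proof}
Put $T=N^\perp\subset H^2(X,\BZ)$, and choose $m>0$ with $mH^2(X,\BZ)\subset N\oplus T$. Let $\mathbb B$ be a small ball in the part of the Kuranishi space where $N$ stays of type $(1,1)$. At each point of $\mathbb B$ the $(1,1)$-part of $T_\BR$ is negative definite. So only finitely many nonzero $\tau\in\frac1mT$ with $\tau^2\geq-c$ become of type $(1,1)$ somewhere on $\mathbb B$. None of them does so at $0$, and we shrink $\mathbb B$ so that none does at all.

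Let $W$ be a primitive MBM class of type $(1,1)$ at a point of $\mathbb B$. Write $W=w+\tau$ with $w\in N_\BQ$ and $\tau\in\frac1mT$. If $\tau\neq0$, then $w^2=W^2-\tau^2>0$, so $W^\perp$ misses the positive cone of $N_\BR$. Together with deformation invariance, this proves (b). Periods of maximal Picard number correspond to rational positive planes in $T_\BR$, and they are dense in $\mathbb B$. We take a disc through $0$ and one such point. If $\mathbb B$ is a point, we take the constant family.

For each facet $F$ choose an integral class $H\in F$. By (b), it is nef and big on a birational model of each $\CX_t$. Hence $h^0(\CX_t,H^k)=\chi(H^k)$ is independent of $t$ for $k>0$, and the relative section ring of $H$ commutes with base change. It is finitely generated by \cite{BCHM}, since our family is pulled back from an algebraic one. Its relative $\mathrm{Proj}$ is a flat family $\CZ_F$ whose fibers are the ample models of $H$.

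For a chamber this gives a smooth family $\CX_C$, fiberwise isomorphic to $\CX$ in codimension one. For $F\subset\overline C$ we get a morphism $\CX_C\to\CZ_F$ which is a small contraction on each fiber. The classes of the contracted curves are spanned by MBM classes orthogonal to $H$. These lie in $N$ by (b), so they stay of Hodge type over $\Delta$. By \cite[Proposition 4.5]{BL}, a deformation of a hyper-K\"ahler manifold in which the contracted classes stay of Hodge type induces a locally trivial deformation of the contraction. This proves (c).
\end{proof}

\subsection{Proof strategy}\label{strategy}
We say that $B\in N_\BR$ is \emph{regular} for a wall $W^\perp$ if $(B,u)\notin\frac12(u,v)+\BZ$ for all $u\in\CU_W$.

Let $C,C'$ be adjacent chambers with common facet $F\subset W^\perp$. A \emph{system of kernels} on $X$ assigns to each such pair, and to each $B$ regular for $W^\perp$, a flop kernel $K_B(C,C')$ over $Z_F$. We require the following.
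\begin{enumerate}
\item[(A)] $K_B(C,C')$ is locally constant in $B$, and it is inverse to $K_B(C',C)$.
\item[(B)] $K_{B+L}(C,C')\simeq K_B(C,C')\otimes(L^{-1}\boxtimes L)$ for $L\in N$.
\item[(C)] If $C_0,C_1,\dots,C_r=C_0$ are the chambers around a facet of codimension two, then for very general $B$ we have
\[
K_B(C_{r-1},C_r)\circ\dots\circ K_B(C_0,C_1)\simeq\CO_\delta.
\]
\end{enumerate}

\begin{prop}\label{present}
A system of kernels on $X$ gives a monodromy action on $\CM_X$, for every $\alpha$ as in Theorem \ref{thm0.3}.
\end{prop}

\begin{proof}
First let $\alpha=0$. The kernels are algebraic by GAGA. The imaginary part of a path in general position crosses finitely many facets of codimension one, and meets no smaller facet. At each crossing the real part $B$ is regular, because the path lies in $\CM_X$. We let $\Phi_\gamma$ be the composition of the functors with kernels $K_B(C,C')$.

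In a homotopy in general position, three things can happen. A crossing can move, two consecutive opposite crossings can appear or cancel, or the imaginary part can pass through a facet of codimension two. By (A), the first two do not change $\Phi_\gamma$. In the third case $B$ is regular for all walls through the facet. By (A) we may replace it by a very general nearby value, and then (C) applies. So $\Phi_\gamma$ depends only on the homotopy class. Conditions (i) and (iii) hold by construction, and (ii) follows from (B).

In general, $\alpha$ is the image of $\beta/d$ for some $\beta\in N^\perp\subset H^2(X,\BZ)$ and $d>0$. Choose a $\mu_d$-gerbe on $X$ with class $\beta$ modulo $d$. By purity, such gerbes and their trivializations extend uniquely across subsets of codimension $\geq2$. In particular we get a gerbe on every $X_C$.

Let $U$ be a small conical neighborhood of a point of $Z_F$. Its preimage in $X_C$ is simply connected \cite{Tak}, and the second rational homology of the preimage is spanned by contracted curves \cite[Section 12.1]{KM}. Since $\beta$ vanishes on all curves, it restricts to zero there. So the gerbe has a trivialization over $U$, which induces one on each of the other models over $Z_F$. Two such trivializations are isomorphic locally on $Z_F$.

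Using these trivializations, we regard $K_B(C,C')$ as a twisted flop kernel over $U$. Lemma \ref{glue} holds for twisted kernels with the same proof, so these local kernels glue. For the same reason (A), (B) and (C) can be checked locally on the contractions, where they are unchanged. We conclude as before.
\end{proof}

It remains to construct a system of kernels. We do this on the fiber $\CX_{t_1}$ of Proposition \ref{family}, which is birational to a moduli space. Theorem \ref{transport} then brings the system back to $X$.

\section{Proof of Theorem \ref{thm0.3}}

We fix a family as in Proposition \ref{family}. We write $Y$ and $Y_C$ for the fibers of $\CX$ and $\CX_C$ over $t_1$. Facets and $B$-fields continue to refer to $N_\BR$, which is a subspace of $\mathrm{Pic}(Y)_\BR$.

\subsection{Mukai vectors}
The transcendental lattice of $Y$ has rank $2$. So the algebraic part of its Mukai lattice is indefinite of rank $22$ or $6$, with a discriminant group generated by two elements. It contains a hyperbolic plane by \cite[Corollary 1.13.5]{Nik}.

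By \cite[Section 2]{MW}, there is then a projective $K3$ or abelian surface $S$, with Mukai lattice $\widetilde\Lambda$, such that $Y$ is birational to a variety $Y_\sigma(v)$. Here $Y_\sigma(v)$ denotes the moduli space $M_\sigma(v)$ of stable objects if $S$ is a $K3$ surface, and an Albanese fiber of $M_\sigma(v)$ if $S$ is abelian. We identify $v^\perp$ with $H^2(Y,\BZ)$ by the Mukai homomorphism. We need the following part of the description of the birational geometry of $Y$.

\begin{thm}[\cite{BM1,BM2,Yos}]\label{BMY}
Let $u\notin\BQ v$ denote an algebraic class in $\widetilde\Lambda$.
\begin{enumerate}
\item[(a)] If $u^2\geq e$ and $0\leq(u,v)\leq v^2/2$, and $u^\perp$ meets the positive cone of $Y$, then $u^\perp$ is a wall.
\item[(b)] The hyperplane $u^\perp$ misses $\Mov(Y)$ if $u^2=0$ and $(u,v)=1$. For a $K3$ surface, the same holds if $u^2=-2$ and $(u,v)=0$.
\item[(c)] Let $\sigma$ be a stability condition in Bridgeland's component with central charge $(-v+i\omega,-)$, where $\omega\in\Mov(Y)$ lies on no wall. Then $Y_\sigma(v)$ is isomorphic to the birational model of $Y$ on which $\omega$ is ample, compatibly with the Mukai homomorphism.
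\item[(d)] Let $\sigma$ as in (c) tend to a stability condition $\sigma_0$ with central charge $(-v+i\omega_0,-)$. Then a curve in $Y_\sigma(v)$ has degree zero for $\omega_0$ exactly when its objects are $S$-equivalent for $\sigma_0$.
\end{enumerate}
\end{thm}

For $\omega\in\Mov(X)$, the charge $(-v+i\omega,-)$ lies in Bridgeland's period domain, by (b). Since $\Mov(X)$ is convex, the covering theorem of \cite{Bri} lifts these charges to a continuous family of stability conditions $\sigma_\omega$.

\begin{lem}\label{factors}
Let $\omega$ lie in the facet $F$. Let $E=E_1\oplus\dots\oplus E_k$ be a $\sigma_\omega$-polystable object of class $v$, with stable summands $E_a$ of classes $v_a$ and $k\geq2$.
\begin{enumerate}
\item[(a)] We have $v_a^2\geq e$ and $(v_a,v)>0$. Each $v_a$ lies in the rational span of $v$ and the classes $W\in N$ of the walls containing $F$.
\item[(b)] Every nonempty proper partial sum $u$ of the $v_a$ satisfies $u\notin\BQ v$ and $(u,v-u)\geq2$.
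\end{enumerate}
\end{lem}

\begin{proof}
Stability gives $v_a^2\geq e$. The central charge of $v_a$ is real and negative, so $(v_a,\omega)=0$ and $(v_a,v)>0$. Hence $0<(u,v)<v^2$, and $u\notin\BQ v$ because $v$ is primitive.

All but at most one of the $v_a$ satisfy $(v_a,v)\leq v^2/2$. By Theorem \ref{BMY}(a) they define walls of $Y$ through $\omega$, and these are walls of $X$ by Proposition \ref{family}(b). The remaining class is $v$ minus the sum of the others. This proves (a).

For the inequality in (b), we may assume by symmetry that $m=(u,v)\leq v^2/2$. The form is negative definite on algebraic classes orthogonal to $v$ and $\omega$. Therefore $u^2<m^2/v^2\leq m/2$, and
\[
(u,v-u)=m-u^2>m/2.
\]
This settles the case $m\geq2$. If $m=1$, then $u^2\leq0$, and Theorem \ref{BMY}(b) excludes $u^2=0$. So $(u,v-u)\geq3$.
\end{proof}

\subsection{Moduli stacks}
By Lemma \ref{factors}(a), the Jordan--H\"older factors of a semistable object of class $v$ keep equal phases as $\omega$ moves in $F$. So the stack of $\sigma_\omega$-semistable objects of class $v$ and phase $1$ depends only on $F$. Let $\FM_F$ be its rigidification by the scalars. It has a proper good moduli space $M_F$ \cite{AHH}.

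If $F\subset\overline{F'}$, then $\FM_{F'}$ is an open substack of $\FM_F$. For a chamber $C$ there are no strictly semistable objects, so $\FM_C=M_C$ is a smooth projective variety. The determinant construction attaches to each $L\in N$ a line bundle on $\FM_F$, compatibly with these inclusions.

When $S$ is abelian, the Albanese maps extend to morphisms $M_F\to S\times\widehat S$. The group $S\times\widehat S$ acts on $\FM_F$, and it acts transitively on the target, so these morphisms are \'etale locally trivial fibrations. In this case, statement (b) below refers to the fibers over a fixed point.

\begin{prop}\label{stacks}
Let $F$ be a facet.
\begin{enumerate}
\item[(a)] Let $E$ be a closed point of $\FM_F$. Put $G=\mathrm{Aut}(E)/\BG_m$, and let $\mu:\Ext^1(E,E)\to\mathfrak g^*$ be the moment map. \'Etale locally on $M_F$, the stack $\FM_F$ is isomorphic near $E$ to $\mu^{-1}(0)/G$. It is a local complete intersection with self-dual cotangent complex.
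\item[(b)] The maps $M_C\to M_F$ can be identified with the contractions $Y_C\to\CZ_{F,t_1}$, for all $F\subset\overline C$ at once and compatibly with the line bundles in $N$. The objects which are stable for $F$ form an open subset of $M_C$ whose complement has codimension $\geq2$.
\end{enumerate}
\end{prop}

\begin{proof}
The local model is the Ext-quiver description of moduli stacks in $2$-Calabi--Yau categories \cite{Dav,DHL}. The Cartan form of the quiver is the negative of the Mukai pairing. So Lemma \ref{factors}(b) is Crawley-Boevey's criterion \cite[Theorems 1.2 and 5.6]{CB}. It shows that $\mu^{-1}(0)$ is an integral complete intersection of the expected dimension, in which the simple representations are dense. The tangent complex of $\FM_F$ is therefore obtained from $R\Hom(E,E)[1]$ by removing the unit and the trace, and it is self-dual by Serre duality. This proves (a).

It follows that the stable locus is dense in $M_F$, and $M_F$ is normal by \cite{CB2}. Thus $M_C\to M_F$ is birational. By Theorem \ref{BMY}(c, d) it is the small contraction defined by $F$. By Lemma \ref{factors}(b), a stratum of strictly polystable objects has dimension at most
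\[
\sum_a(v_a^2+2)\leq\sum_a(v_a,v)=v^2=\dim M_F-2.
\]
Since the contraction is small, the preimage of the stratum in $M_C$ has codimension $\geq2$.

Hence the identity on objects defines birational maps among all the $M_C$, and these maps preserve the determinant line bundles. We choose the isomorphism of Theorem \ref{BMY}(c) for one chamber, and transport it to the other chambers by these maps. This proves (b).
\end{proof}

\subsection{Windows}
We recall Halpern-Leistner's theorem in the form that applies to $\FM_F$. Let $B\in N_\BR$. For a map $\lambda:B\BG_m\to\FM_F$, let $\wt_\lambda(B)$ be the weight of $B$, defined by linearity. Let $n_\lambda$ be the weight of the determinant of the positive-weight part of $\lambda^*\mathbb L_{\FM_F}$.

The \emph{window} $\FW_F(B)\subset D^b(\FM_F)$ consists of the complexes $A$ such that, for every $\lambda$,
\begin{itemize}
\item all weights of $\lambda^*A$ are $\geq\wt_\lambda(B)-n_\lambda/2$, and
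\item all weights of $\lambda^*R\mathcal{H}om(A,\CO)$ are $\geq-\wt_\lambda(B)-n_\lambda/2$.
\end{itemize}
It is immediate that
\begin{equation}\label{formal}
\FW_F(B+L)=\FW_F(B)\otimes L,\qquad \FW_F(B)|_{\FM_{F'}}\subset\FW_{F'}(B)
\end{equation}
for $L\in N$ and $F\subset\overline{F'}$.

Let $E=E_1\oplus\dots\oplus E_k$ be a closed point, with maximal torus $\BG_m^k/\BG_m\subset G$. For a cocharacter $\lambda$ of this torus, let $\eta_\lambda$ be the sum of its positive weights on $\Ext^1(E,E)$. Define a polytope of real characters by
\[
\nabla_E=\{\chi:\ |\langle\chi,\lambda\rangle|\leq\eta_\lambda/2\ \text{ for all }\lambda\}.
\]
The class $B$ defines a real character of the torus, which we denote by $B_E$.

\begin{thm}[{\cite[Sections 3.2, 3.3]{DHL}, \cite[Section 5]{HLS}}]\label{window}
Let $F$ be a facet.
\begin{enumerate}
\item[(a)] A complex lies in $\FW_F(B)$ if and only if, in the local model at every closed point $E$, its direct image on $\Ext^1(E,E)$ has a derived fiber at the origin with all weights in $B_E+\nabla_E$.
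\item[(b)] Assume that for no closed point $E$ does the boundary of $B_E+\nabla_E$ contain an integral character. Then for every chamber $C$ with $F\subset\overline C$, restriction is an $M_F$-linear equivalence
\[
r_C:\FW_F(B)\xrightarrow{\simeq}D^b(M_C).
\]
\end{enumerate}
\end{thm}

The theorem in \cite{DHL} concerns a stack with a good moduli space and a self-dual cotangent complex, and the semistable locus of a generic class $\ell$. The first two hypotheses hold by Proposition \ref{stacks}(a). For $\ell$ we take a general class of $N_\BQ$ pointing from $F$ into $C$. It pairs nontrivially with every class $u$ of Lemma \ref{factors}(b), and its semistable locus is $M_C$.

\begin{lem}\label{boundary}
If the boundary of $B_E+\nabla_E$ contains an integral character, then $(B,u)\in\frac12(u,v)+\BZ$ for the class $u$ of some nonzero proper summand of $E$.
\end{lem}

\begin{proof}
For $\lambda=(\lambda_1,\dots,\lambda_k)$ we have
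\[
\eta_\lambda=\sum_{a<b}\dim\Ext^1(E_a,E_b)\,|\lambda_a-\lambda_b|.
\]
This function is linear on each cone where the order of the $\lambda_a$ is fixed. These cones are spanned by the indicator vectors $\lambda_I$ of nonempty proper subsets $I\subset\{1,\dots,k\}$. So $\nabla_E$ is cut out by the inequalities for the $\lambda_I$.

Let $E_I=\bigoplus_{a\in I}E_a$ have class $u$. Then $\langle B_E,\lambda_I\rangle=\pm(B,u)$. Riemann--Roch and Serre duality give
\[
\eta_{\lambda_I}=\dim\Ext^1(E_I,E_{I^c})=(u,v-u)+2\dim\Hom(E_I,E_{I^c})\equiv(u,v)\pmod 2,
\]
since $u^2$ is even. The lemma follows.
\end{proof}

\begin{prop}\label{special}
The varieties $Y_C$ carry a system of kernels.
\end{prop}

\begin{proof}
Let $C,C'$ be adjacent along a facet $F\subset W^\perp$, and let $B$ be regular for $W^\perp$. By Lemma \ref{factors}(a), the stable summands of a strictly polystable point of $\FM_F$ give a decomposition of the form (\ref{partition}). So the classes $u$ of Lemma \ref{boundary} lie in $\CU_W$, and Theorem \ref{window}(b) gives an $M_F$-linear equivalence
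\[
r_{C'}\circ r_C^{-1}:D^b(M_C)\xrightarrow{\simeq}D^b(M_{C'}).
\]
If $S$ is abelian, we base change it to the fixed Albanese fiber. Let $K_B(C,C')$ be the resulting kernel on $Y_C\times Y_{C'}$.

By linearity, this kernel and its inverse are supported on the fiber product over $\CZ_{F,t_1}$. Over the stable locus both restriction functors are the identity, so there the kernel is the structure sheaf of the graph. By Proposition \ref{stacks}(b) and Lemma \ref{diag}, the same holds over the whole smooth locus. Thus $K_B(C,C')$ is a flop kernel.

As $B$ moves through regular values, the set of integral characters in each $B_E+\nabla_E$ is constant by Lemma \ref{boundary}. So $\FW_F(B)$ is constant by Theorem \ref{window}(a), which gives (A). The first relation in (\ref{formal}) gives (B).

Finally, let $F_0$ be a facet of codimension two, surrounded by the chambers $C_0,\dots,C_r=C_0$. Let $F_j$ be the facet between $C_{j-1}$ and $C_j$. By Lemma \ref{factors}, the class $u$ of a nonzero proper summand of a closed point of $\FM_{F_0}$ defines a nonzero linear form on $N_\BR$. So Theorem \ref{window}(b) applies to $F_0$ when $B$ is very general, and we get equivalences
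\[
\rho_j:\FW_{F_0}(B)\xrightarrow{\simeq}D^b(M_{C_j}).
\]
By (\ref{formal}), both $\rho_{j-1}$ and $\rho_j$ factor through the restriction $\FW_{F_0}(B)\to\FW_{F_j}(B)$. Hence the equivalence attached to $F_j$ is $\rho_j\circ\rho_{j-1}^{-1}$. The composition of these functors for $j=1,\dots,r$ is the identity as an $M_{F_0}$-linear functor, and this gives (C).
\end{proof}

\subsection{End of proof}
We shrink $\Delta$ to a relatively compact disc containing $0$ and $t_1$. By Proposition \ref{family}(c) and Theorem \ref{transport}, each kernel of Proposition \ref{special} extends uniquely to a flop kernel $\mathcal K_B(C,C')$ on $\CX_C\times_\Delta\CX_{C'}$ over $\CZ_F$.

Each of the conditions (A), (B), (C) asserts that two flop kernels are isomorphic. In (A) and (B) these are kernels over $\CZ_F$; for (B) we use that $L$ extends to the family. In (C) they are kernels over $\CZ_{F_0}$, since the contraction defined by $F_0$ factors through those defined by the $F_j$. All these isomorphisms exist over $t_1$. By the injectivity in Theorem \ref{transport}, they exist over the whole disc.

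Restricting to $t=0$, we obtain a system of kernels on $X$. Proposition \ref{present} now gives Theorem \ref{thm0.3}, and Theorem \ref{thm0.2} is the case $\alpha=0$. \qed

\end{document}
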